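\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Symmetrization for higher Neumann eigenvalues]{Symmetrization for higher Neumann eigenvalues and their maximization in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest value of the $k$-th Neumann eigenvalue among domains of $\R^N$ of given volume, and among densities $0\le\rho\le1$ of given mass. For $k\le N$ we prove a symmetrization principle: every density can be averaged over the isometries fixing a suitable affine subspace of dimension $k-1$ without lowering any of its first $k$ eigenvalues. The problem for densities thus reduces to $k$ variables, whatever the dimension.

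For each fixed $k$ we deduce the exact asymptotics, as $N\to\infty$, of the largest volume compatible with $\mu_k\ge1$. It is the same for domains and for densities, and is given by an entropy maximization problem in $\R^{k-1}$. Almost optimal densities are close to characteristic functions of solids of revolution. Finally, if $k/N\to\alpha\in[0,1]$ with $k\le N$, the maximal eigenvalue at unit volume tends to $2^{\alpha}\,2\pi e$, and products of two balls reach this limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sharp inequalities for eigenvalues are usually obtained by symmetrization. With Neumann boundary conditions the classical rearrangements do not apply, and beyond the first eigenvalue one has to preserve orthogonality to eigenfunctions which are not known. For this reason very few sharp bounds are available. In this paper we give a symmetrization which applies to all Neumann eigenvalues of index at most the dimension, and we use it to solve their maximization problem asymptotically in high dimension.

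For a bounded, open, Lipschitz set $\Om\subset\R^N$, not necessarily connected, let $0=\mu_0(\Om)\le\mu_1(\Om)\le\dots$ be the eigenvalues of the Neumann Laplacian. The problem is to find
\begin{equation}\label{dom}
\mu_k^\circ(N):=\sup\big\{|\Om|^{2/N}\mu_k(\Om):\ \Om\subset\R^N\text{ bounded, open and Lipschitz}\big\}
\end{equation}
and to describe the sets which realize or approach this value.

For $k=1$ the ball is optimal, by the theorems of Szeg\H{o} \cite{Sz54} and Weinberger \cite{We56}. For $k=2$ two equal balls are optimal; this is due to Girouard, Nadirashvili and Polterovich \cite{GNP09} for simply connected planar competitors, and to Bucur and Henrot \cite{BH19} in general. For $k\ge3$ and $N\ge2$, what we know of the optimal sets from the literature is numerical \cite{AF12,AO17}. The sharp inequality for $\sum_{j\le N}1/\mu_j$ proved by He, Li and Tang \cite{HLT26} does not bound an individual $\mu_k$, $k\ge2$, since $\mu_1$ may be small.

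For general $k$, P\'olya's conjecture predicts $\mu_k^\circ(N)\le4\pi^2(k/\om_N)^{2/N}$, where $\om_N$ is the volume of the unit ball. Kr\"oger \cite{Kr92} proved this up to the factor $(1+\frac N2)^{2/N}$, and Tang and Wang \cite{TW26} have recently proved P\'olya's inequality for simply connected planar Lipschitz domains. When $k\le N$ and $N$ is large, the bounds of P\'olya and Kr\"oger are both close to $2\pi N/e$. We shall see that the true value remains bounded.

\medskip
Our starting point is the paper of Bucur, Martinet and Oudet \cite{BMO}. Given $\rho\in L^1(\R^N)$ with $\rho\ge0$ and $\rho\not\equiv0$, put
\begin{equation}\label{def}
\mu_k(\rho):=\inf_S\max_{u\in S\setminus\{0\}}\frac{\int\rho|\nabla u|^2}{\int\rho u^2},
\end{equation}
where $S$ runs over the subspaces of $C_c^\infty(\R^N)$ of dimension $k+1$ which embed injectively in $L^2(\rho)$. Building on \cite{BH19}, these authors replace \eqref{dom} by
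\begin{equation}\label{dens}
\mu_k^*(N):=\sup\Big\{\Big(\int\rho\Big)^{2/N}\mu_k(\rho):\ 0\le\rho\le1\Big\}\ \ge\ \mu_k^\circ(N).
\end{equation}
They show that \eqref{dens} is attained by a finite collection of densities, and they solve it for $N=1$. The two suprema coincide for $k=1,2$. They ask whether this persists for larger $k$, and what the optimal densities look like. In their planar computations these are close to characteristic functions, but apparently not equal to them.

It is convenient to fix the eigenvalue and to maximize the mass. By scaling,
\[
M_k(N):=\mu_k^*(N)^{N/2}\qquad\text{and}\qquad M_k^\circ(N):=\mu_k^\circ(N)^{N/2}
\]
are the suprema of the mass, and of the volume, under the constraint $\mu_k\ge1$. The ratio $M_k/M_1$ measures this mass in units of the optimal ball, so $k$ disjoint balls give the value $k$. We address three questions.

\medskip
\noindent{\it Can the optimal densities be taken symmetric?}
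If $L$ is an affine subspace of dimension $k-1$, the isometries fixing every point of $L$ form a group isomorphic to $O(N-k+1)$. Let $\rho_L$ be the average of $\rho$ over this group. It has the same mass as $\rho$, and $\rho_L\le1$ if $\rho\le1$.

\begin{theorem}[Symmetrization]\label{th1}
Let $1\le k\le N$ and let $\rho\in L^1(\R^N)$, $\rho\ge0$, $\rho\not\equiv0$. There is an affine subspace $L$ of dimension $k-1$ such that
\begin{equation}\label{hardy}
\int\rho\Big(|\nabla f|^2+\frac{N-k}{\dist(\cdot,L)^2}\,f^2\Big)\ge\mu_k(\rho)\int\rho f^2
\end{equation}
for all bounded Lipschitz functions $f$ vanishing on $L$. For this subspace,
\begin{equation}\label{sym}
\mu_j(\rho_L)\ge\mu_j(\rho)\qquad\text{for } j=1,\dots,k.
\end{equation}
\end{theorem}

Hence \eqref{dens} may be restricted to $O(N-k+1)$-invariant densities, and every maximizer produces an invariant one. The same holds for any nondecreasing function of $\mu_1,\dots,\mu_k$. For instance, the maximization of $\mu_3$ among densities is a problem in three variables in every dimension $N\ge3$. No regularity of $\rho$ is assumed, and its spectrum need not be discrete.

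For $k=1$ the subspace is a point, which plays the role of Weinberger's center. Symmetry about subspaces of low dimension was obtained by Mari\c{s} \cite{Ma09} for minimizers of integral functionals under finitely many constraints. His argument reflects one half of a minimizer, an operation which does not control $\mu_k$. Here the essential feature of densities is that they can be averaged.

\medskip
\noindent{\it Do domains and densities give the same value?}
We prove that they do in the limit $N\to\infty$, up to a factor $1+o(1)$ in the volume, that is, $1+o(1/N)$ in the eigenvalue. Let $\mathcal P_k$ be the set of probability densities $p$ on $\R^{k-1}$ with $\mu_k(p)\ge1$. Let $h(p)=-\int p\log p$ be the entropy, and set
\begin{equation}\label{Z}
H_k:=\sup_{p\in\mathcal P_k}h(p),\qquad Z_k:=(2\pi e)^{-\frac{k-1}2}e^{H_k},
\end{equation}
with $H_1=0$ and $Z_1=1$.

\begin{theorem}[Fixed index, high dimension]\label{th2}
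For every $k\ge1$ we have $0<Z_k<\infty$ and, as $N\to\infty$,
\begin{equation}\label{asym}
M_k^\circ(N)\sim M_k(N)\sim Z_k\sqrt{\frac e{\pi N}}\,(2\pi e)^{N/2}.
\end{equation}
Moreover, let $\rho_N:\R^N\to[0,1]$ satisfy $\mu_k(\rho_N)\ge1$ and $\int\rho_N\sim M_k(N)$. Then there are Euclidean coordinates $(x,y)\in\R^{k-1}\times\R^{N-k+1}$ and measurable functions $R_N\ge0$ such that
\begin{equation}\label{stab}
\int\big|\rho_N-1_{\{|y|<R_N(x)\}}\big|=o\Big(\int\rho_N\Big).
\end{equation}
\end{theorem}

The second statement applies in particular to almost optimal domains. It also shows that almost optimal densities are nearly characteristic functions in high dimension.

\medskip
\noindent{\it How does the maximum grow with $k$?}
The cases $k=1,2$ suggest that $M_k/M_1$ should be about $k$. In the whole range $k\le N$ it is in fact exponential in $k$.

\begin{theorem}[Sharp growth]\label{th3}
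There are absolute constants $c,C>0$ such that, for all $2\le k\le N$,
\begin{equation}\label{growth}
c\,k^{-1/2}\,2^{k/2}\le\frac{M_k^\circ(N)}{M_1(N)}\le\frac{M_k(N)}{M_1(N)}\le2^{k/2}\exp\big(Ck^{3/4}\log^2k\big).
\end{equation}
The lower bound is given by the Cartesian product of two balls, of dimensions $k-1$ and $N-k+1$. In particular, as $N\to\infty$ and uniformly in $1\le k\le N$,
\[
\mu_k^\circ(N)=2\pi e\,2^{k/N}+o(1),\qquad\mu_k^*(N)=2\pi e\,2^{k/N}+o(1).
\]
\end{theorem}

We do not prove that \eqref{dom} has a solution, nor that $\mu_k^\circ(N)=\mu_k^*(N)$ exactly in a given dimension. Our results say nothing about $k>N$, and so leave P\'olya's conjecture open.

\medskip
Section \ref{s2} is devoted to the symmetrization. In Section \ref{s3} we study the entropy problem and prove Theorem \ref{th2}. In Section \ref{s4} we estimate $Z_k$ and prove Theorem \ref{th3}. Throughout, $n:=k-1$ and $m:=N-k+1$.

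\section{Symmetrization: proof of Theorem \ref{th1}}\label{s2}

Let $\mathcal X_\rho$ be the space of locally Lipschitz functions $u$ with $\int\rho(u^2+|\nabla u|^2)<\infty$. By cutoff and mollification, one may replace $C_c^\infty$ by $\mathcal X_\rho$ in \eqref{def}. For $\lambda\ge0$ we write
\[
Q_{\rho,\lambda}(u,v)=\int\rho\,(\nabla u\cdot\nabla v-\lambda uv),\qquad Q_{\rho,\lambda}(u)=Q_{\rho,\lambda}(u,u).
\]
A density need not have eigenfunctions. The following lemma takes their place.

\begin{lemma}\label{lin}
If $\mu_k(\rho)\ge\lambda$, there are $\vphi_1,\dots,\vphi_k\in\mathcal X_\rho$ such that, for $u\in\mathcal X_\rho$,
\[
Q_{\rho,\lambda}(u,\vphi_j)=0\ \text{ for } j=1,\dots,k\quad\Longrightarrow\quad Q_{\rho,\lambda}(u)\ge0.
\]
Conversely, if $Q_{\rho,\lambda}\ge0$ on a subspace of $C_c^\infty$ of codimension at most $k$, then $\mu_k(\rho)\ge\lambda$.
\end{lemma}

\begin{proof}
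A subspace on which $Q_{\rho,\lambda}$ is negative definite embeds in $L^2(\rho)$, so it has dimension at most $k$. Take one of maximal dimension, and let $\vphi_1,\dots,\vphi_k$ span it. A function which is $Q_{\rho,\lambda}$-orthogonal to it and has $Q_{\rho,\lambda}<0$ would enlarge it. The converse holds because a subspace of dimension $k+1$ meets nontrivially every subspace of codimension at most $k$.
\end{proof}

We use a known theorem of Borsuk--Ulam type, see \cite{FH88,CCFH}. It is also the topological ingredient of the center transversal theorem \cite{ZV90}. Let $\mathcal S$ be the Stiefel manifold of $m\times(m+k)$ matrices with orthonormal rows.

\begin{lemma}\label{BU}
Let $\Gamma:\mathcal S\to\R^{m\times k}$ be continuous, with $\Gamma(OA)=O\Gamma(A)$ for all $O\in O(m)$. Then $\Gamma$ has a zero.
\end{lemma}

\begin{proof}
Such maps are the sections of a vector bundle of rank $mk$ over the Grassmannian $\mathcal S/O(m)$, which is a closed manifold of dimension $mk$. The map sending $A$ to its first $k$ columns is a section with exactly one zero, and this zero is transversal. So the Euler number modulo $2$ is $1$, and every section vanishes somewhere.
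\end{proof}

\smallskip
\noindent{\bf A compact family of subspaces.}
As $m+k=N+1$, we can write $A\in\mathcal S$ as $A=(B,b)$, with $B\in\R^{m\times N}$, $b\in\R^m$ and $BB^T+bb^T=I$. When $|b|<1$, define for $z\in\R^N$
\[
y_A(z)=(I-bb^T)^{-1/2}(Bz+b),\qquad d_A=|y_A|,\qquad e_A=y_A/|y_A|.
\]
The linear part of $y_A$ has orthonormal rows. Hence $L_A=\{y_A=0\}$ is an affine subspace of dimension $k-1$, and $d_A=\dist(\cdot,L_A)$. When $|b|=1$, we set $L_A=\emptyset$, $d_A\equiv+\infty$ and $e_A\equiv b$.

Since $y_A$ is $1$-Lipschitz and $y_A(0)=b/\sqrt{1-|b|^2}$, the function $d_A(z)\in[0,+\infty]$ is continuous in $(A,z)\in\mathcal S\times\R^N$. The same is true of $e_A(z)$ where $d_A(z)>0$. In all cases,
\[
d_{OA}=d_A,\qquad e_{OA}=Oe_A,\qquad|\nabla e_A|^2=\frac{m-1}{d_A^2}.
\]

\begin{proof}[Proof of inequality \eqref{hardy}]
Let $\mu=\mu_k(\rho)$; we may assume $\mu>0$. Write $Q=Q_{\rho,\mu}$ and
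\[
\mathcal E_A(f)=\int\rho\Big(|\nabla f|^2+\frac{m-1}{d_A^2}f^2-\mu f^2\Big).
\]
Assume that \eqref{hardy} fails for every $L$. Then for each $A_0\in\mathcal S$ there is a bounded Lipschitz function $f$, vanishing on $L_{A_0}$, with $\mathcal E_{A_0}(f)<0$. If $L_{A_0}=\emptyset$, take $f\equiv1$. Replacing $f$ by $|f|$, we may assume $f\ge0$.

\smallskip
\noindent{\bf Step 1. A continuous choice of $f$.}
Let $c$ be strictly larger than the Lipschitz constant of $f$. If $z\notin L_{A_0}$, then $f(z)<c\,d_{A_0}(z)$, so $\min(f,cd_A)=f$ near $z$ when $A$ is close to $A_0$. The integrand of $\mathcal E_A(\min(f,cd_A))$ is bounded by $(mc^2+\mu\|f\|_\infty^2)\rho$. By dominated convergence,
\[
\mathcal E_A\big(\min(f,cd_A)\big)<0
\]
for $A$ in a neighborhood of $A_0$. As $d_{OA}=d_A$, this neighborhood can be taken $O(m)$-invariant.

Cover $\mathcal S$ by finitely many such neighborhoods, with data $(f_i,c_i)$. Choose continuous $O(m)$-invariant functions $\chi_i$, supported in them, with $\sum\chi_i^2=1$. Put
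\[
f_{i,A}=\min(f_i,c_id_A),\qquad f_A=\Big(\sum_i\chi_i(A)^2f_{i,A}^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $|\nabla f_A|^2\le\sum_i\chi_i(A)^2|\nabla f_{i,A}|^2$ almost everywhere. This is the familiar convexity of the Dirichlet integral as a function of $f^2$, see \cite{BBL81}. Therefore
\begin{equation}\label{neg}
\mathcal E_A(f_A)\le\sum_i\chi_i(A)^2\,\mathcal E_A(f_{i,A})<0\qquad\text{for all }A\in\mathcal S.
\end{equation}

\smallskip
\noindent{\bf Step 2. Orthogonality.}
Consider the fields $V_A=f_Ae_A:\R^N\to\R^m$, extended by $0$ on $L_A$. Since $|e_A|=1$,
\begin{equation}\label{field}
|V_A|^2=f_A^2,\qquad|\nabla V_A|^2=|\nabla f_A|^2+\frac{m-1}{d_A^2}f_A^2.
\end{equation}
We have $f_A\le(\max c_i)\,d_A$. So the fields $V_A$ are bounded and Lipschitz, uniformly in $A$, and $A\mapsto V_A(z)$ is continuous for every $z$. It follows that $A\mapsto(V_A,\nabla V_A)$ is continuous for the weak-$*$ topology of $L^\infty$.

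Let $\vphi_1,\dots,\vphi_k$ be given by Lemma \ref{lin} with $\lambda=\mu$. The functions $\rho\vphi_j$ and $\rho\nabla\vphi_j$ are integrable. Hence
\[
\Gamma(A)=\big(Q(V_A^i,\vphi_j)\big)_{1\le i\le m,\ 1\le j\le k}
\]
is continuous, and $\Gamma(OA)=O\Gamma(A)$. By Lemma \ref{BU} it vanishes at some $A$. For this $A$, Lemma \ref{lin} and \eqref{field} give
\[
0\le\sum_{i=1}^mQ(V_A^i)=\mathcal E_A(f_A),
\]
which contradicts \eqref{neg}.
\end{proof}

\smallskip
\noindent{\bf Invariant densities.}
Choose coordinates $(x,y)\in\R^n\times\R^m$ in which $L=\{y=0\}$. We call a function \emph{invariant} if it depends only on $x$ and $r=|y|$.

\begin{lemma}\label{split}
Let $\sigma$ be an invariant density and let $\lambda\ge0$. Assume that
\begin{enumerate}
\item[(a)] $Q_{\sigma,\lambda}\ge0$ on a subspace of codimension at most $j$ of the invariant functions in $C_c^\infty(\R^N)$;
\item[(b)] $Q_{\sigma,\lambda}(f)+(m-1)\int\sigma f^2r^{-2}\ge0$ for all invariant bounded Lipschitz functions $f$ vanishing on $L$.
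\end{enumerate}
Then $\mu_j(\sigma)\ge\lambda$.
\end{lemma}

\begin{proof}
Denote by $\langle\cdot\rangle$ the average over the spheres $\{x\}\times\{|y|=r\}$. For $u\in C_c^\infty$, let $\bar u=\langle u\rangle$, $v=u-\bar u$ and $f=\langle v^2\rangle^{1/2}$. The function $f$ is admissible in (b). We use the Cauchy--Schwarz inequality for the derivatives of $v$ in $x$ and $r$. If $m\ge2$, we use the Poincar\'e inequality on $\mathbb S^{m-1}$ for the angular derivatives. This gives
\[
\langle|\nabla v|^2\rangle\ge|\nabla f|^2+(m-1)f^2r^{-2}.
\]
So $Q_{\sigma,\lambda}(v)\ge0$ by (b). The form $Q_{\sigma,\lambda}$ is $O(m)$-invariant, whence $Q_{\sigma,\lambda}(\bar u,v)=0$ and $Q_{\sigma,\lambda}(u)\ge Q_{\sigma,\lambda}(\bar u)$. We conclude by (a) and Lemma \ref{lin}.
\end{proof}

\begin{proof}[Proof of inequality \eqref{sym}]
An invariant function has the same integral against $\rho$ and against $\rho_L$. Apply Lemma \ref{split} with $\sigma=\rho_L$ and $\lambda=\mu_j(\rho)\le\mu_k(\rho)$. Assumption (a) follows from Lemma \ref{lin} for $\rho$, and (b) follows from \eqref{hardy}.
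\end{proof}

\begin{remark}
For $k=N$ the potential in \eqref{hardy} vanishes, and we obtain a spectral ham sandwich theorem. Every domain of $\R^N$ can be cut by a hyperplane so that on both sides the first eigenvalue, with a Dirichlet condition on the cut and Neumann conditions elsewhere, is at least $\mu_N$.
\end{remark}

\section{The limit of high dimension. Proof of Theorem \ref{th2}}\label{s3}

We first collect some properties of the entropy problem \eqref{Z}. We then bound $M_k$ from above by means of \eqref{hardy}, and bound $M_k^\circ$ from below by an explicit construction. Two elementary facts will be used several times.

\smallskip
\noindent{\it Contraction.} If a $1$-Lipschitz map $\Phi$ sends the measure $\rho\,dz$ to a measure $p\,dx$, then $\mu_k(p)\ge\mu_k(\rho)$. To see this, use the test functions $u\circ\Phi$.

\smallskip
\noindent{\it Products.} Let $p$ be a probability density, and let $\nu$ be one satisfying $\Var_\nu g\le a\int|\nabla g|^2\nu$ for all $g$. Given a bounded Lipschitz function $F(x,s)$, let $\bar F(x)=\int F(x,s)\nu(s)\,ds$. With expectations taken for $p\otimes\nu$, we have $\E F^2\le\E\bar F^2+a\E|\nabla_sF|^2$ and $\E|\nabla\bar F|^2\le\E|\nabla_xF|^2$. Hence
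\begin{equation}\label{prod}
\E|\nabla\bar F|^2\ge\lambda\E\bar F^2\quad\Longrightarrow\quad\E\big(|\nabla_xF|^2+a\lambda|\nabla_sF|^2\big)\ge\lambda\E F^2.
\end{equation}
It is classical that $a=1$ is admissible for the standard Gaussian, and $a=4$ for the density $e^{-s}$ on $(0,\infty)$.

\smallskip
The next lemma controls the concentration of mass by disjointly supported test functions, in the spirit of \cite{GNY04} and \cite{BMO}.

\begin{lemma}\label{sqrt}
If $p$ is a probability density on $\R^d$ with $\mu_k(p)\ge1$, then $\int\sqrt p\le C_d\sqrt k$, where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Tile $\R^d$ by a grid of cubes of side $T$, with $T^2=4\cdot3^d$. Write $p(K)$ for the mass of a cube $K$, and $3K$ for the concentric cube of side $3T$. Call $K$ a peak if $p(3K)<T^2p(K)$. In that case $(1-\dist(\cdot,K)/T)_+$ is supported in $3K$ and has $Q_{p,1}<0$. So at most $k$ peaks have nonoverlapping triples. Sorting the cubes according to their position modulo $3$, we see that there are at most $3^dk$ peaks.

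If $p(K)>0$ and $K$ is not a peak, some neighbor of $K$ has mass at least $4p(K)$. Iterating, we reach a peak $K+Tv$, with $v\in\Z^d$, such that $p(K)\le4^{-|v|_\infty}p(K+Tv)$. By the Cauchy--Schwarz inequality,
\[
\int\sqrt p\le T^{d/2}\sum_K\sqrt{p(K)}\le T^{d/2}\sum_{v\in\Z^d}2^{-|v|_\infty}\sum_{K'\text{ peak}}\sqrt{p(K')}\le C_d\sqrt k.\qedhere
\]
\end{proof}

Since $-p\log p\le\sqrt p$, the entropy is well defined in $[-\infty,\infty)$ on $\mathcal P_k$, and $H_k<\infty$. The standard Gaussian shows that $H_k>-\infty$.

We call a probability density \emph{regular} if it is smooth and positive on a closed cube, and zero outside.

\begin{lemma}\label{approx}
Let $k\ge2$.
\begin{enumerate}
\item[(i)] As $\theta\downarrow0$, $\ \sup_{p\in\mathcal P_k}\frac1\theta\big(\int p^{1-\theta}-1\big)\le H_k+o(1)$.
\item[(ii)] $H_k$ is the supremum of $h(p)$ over the regular densities $p$ on $\R^n$ with $\mu_k(p)>1$.
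\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ have density $p\in\mathcal P_k$, let $G$ be an independent standard Gaussian vector, and let $0<\vps<1$. Let $q$ be the density of $X+\vps G$. By Lemma \ref{lin} and \eqref{prod}, the law of $(X,G)$ has $\mu_k\ge1$. Contraction and scaling give $\mu_k(q)\ge(1+\vps^2)^{-1}$. So, with constants independent of $p$,
\[
q\le C_\vps,\qquad\int\sqrt q\le C,\qquad h(q)\le H_k+\tfrac n2\log(1+\vps^2).
\]
By concavity, $h(q)\ge h(p)$ and $\int q^{1-\theta}\ge\int p^{1-\theta}$.

For $\theta\le\frac14$, Taylor's formula in $\theta$ gives $q^{1-\theta}\le q-\theta q\log q+C'_\vps\theta^2\sqrt q$. We integrate, and let first $\theta$ and then $\vps$ tend to $0$. This proves (i).

For (ii), fold $\R^n$ onto the cube $[-T,T]^n$ by the group generated by the reflections in its faces. This map is $1$-Lipschitz. The image density $q_T$ is the sum of the reflected copies of $q$. It is smooth and positive on the cube, bounded uniformly in $T\ge1$, and satisfies $\mu_k(q_T)\ge\mu_k(q)$. Also $q_T\to q$ in $L^1$ as $T\to\infty$, and $\int\sqrt{q_T}\le\int\sqrt q$. Since $t\log t$ is $\frac34$-H\"older on bounded intervals,
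\[
|h(q_T)-h(q)|\le C\int|q_T-q|^{3/4}\le C\Big(\int|q_T-q|\int|q_T-q|^{1/2}\Big)^{1/2}\longrightarrow0.
\]
A homothety of ratio $(1+\vps^2)^{-1}$ makes $\mu_k$ strictly larger than $1$ and lowers the entropy by $n\log(1+\vps^2)$. Letting $\vps\to0$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
When $k=1$ the variable $x$ is absent; in what follows one then reads $p=1$, $h(p)=0$ and $\mu_1(p)=2$. Let $m\ge5$, and put
\[
\theta=\frac2m,\qquad v_m=\om_m\Big(\frac{m-1}{1-\theta}\Big)^{m/2}.
\]
We have $\frac{m-1}{1-\theta}=m+1+\frac2{m-2}$. By Stirling's formula,
\[
v_m\sim\om_m(m+1)^{m/2}\sim\sqrt{\frac e{\pi m}}\,(2\pi e)^{m/2}.
\]
So \eqref{asym} amounts to $M_k^\circ\sim M_k\sim v_me^{H_k}$.

\smallskip
\noindent{\bf Step 1. Upper bound for densities.}
Let $0\le\rho\le1$ have mass $M$ and $\mu_k(\rho)\ge1$. Take coordinates in which the subspace of Theorem \ref{th1} is $\{y=0\}$. Define $p$ and $R$ by
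\begin{equation}\label{marg}
Mp(x)=\int_{\R^m}\rho(x,y)\,dy=\om_mR(x)^m.
\end{equation}
By contraction, $p\in\mathcal P_k$. We use \eqref{hardy} with $f=\min(1,|y|/\vps)$ and let $\vps\to0$. This gives
\begin{equation}\label{inv}
M\le(m-1)\int\rho\,|y|^{-2}.
\end{equation}
Indeed, either the right-hand side is infinite, or the gradient term tends to $0$ by dominated convergence.

Fix $x$ with $0<p(x)<\infty$, and consider the probability measure $\rho(x,y)\,dy/(Mp(x))$. Since $\rho\le1$, the variable $t=(|y|/R(x))^m$ has under this measure a density at most $1$ on $(0,\infty)$. Let $\delta=\delta(x)$ be the probability of $\{t>1\}$. The mean of $t^{-\theta}$ is then at most
\[
\int_0^{1-\delta}t^{-\theta}dt+\int_1^{1+\delta}t^{-\theta}dt\le\frac1{1-\theta}-\theta\delta^2,
\]
because $(1-s)^{-\theta}-(1+s)^{-\theta}\ge2\theta s$ for $0\le s<1$. Now $|y|^{-2}=\big(\om_m/(Mp)\big)^\theta t^{-\theta}$, so \eqref{inv} yields
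\[
\Big(\frac M{v_m}\Big)^\theta\le\int p^{1-\theta}-\theta(1-\theta)\int p^{1-\theta}\delta^2.
\]
Using $\log s\le s-1$, we get
\begin{equation}\label{key}
\log\frac M{v_m}+(1-\theta)\int p^{1-\theta}\delta^2\le\frac1\theta\Big(\int p^{1-\theta}-1\Big).
\end{equation}
By Lemma \ref{approx}(i), $M_k(N)\le(1+o(1))\,v_me^{H_k}$.

\smallskip
\noindent{\bf Step 2. Lower bound for domains.}
We realize a density as the marginal of a solid of revolution. This device is classical; it was used for Neumann eigenfunctions in \cite{dD24}. Here we need the eigenvalue up to an error $o(1/N)$.

Let $p$ be a regular density on a cube $K$ with $\mu_k(p)>1$, and let $h=h(p)$. Note that $\mu_1(p)>0$. Constants in this step may depend on $p$. Set
\[
R(x)=\sqrt{m+1}\,\big(e^hp(x)\big)^{1/m},\qquad\Om=\{(x,y):\ x\in\operatorname{int}K,\ |y|<R(x)\}.
\]
This is a bounded Lipschitz domain of volume $\om_m(m+1)^{m/2}e^h$. We check the assumptions of Lemma \ref{split} for $\sigma=1_\Om$ and $j=k$.

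Write $r=R(x)e^{-s/m}$ with $s>0$. The uniform probability measure on $\Om$ becomes $p(x)e^{-s}dx\,ds$; we denote its expectation by $\E$. An invariant function $f(x,r)$ becomes a function $F(x,s)$, and
\[
\partial_sF=-\frac rm\,\partial_rf,\qquad\nabla_xF=\nabla_xf+\frac rm\,\partial_rf\,\nabla\log p.
\]
Since $r\le C\sqrt m$ on $\Om$,
\[
|\nabla_xF|^2+4\mu_k(p)|\partial_sF|^2\le(1+C/m)|\nabla f|^2.
\]
By Lemma \ref{lin} and \eqref{prod} with $\lambda=\mu_k(p)$, under $k$ linear conditions on $f$ we have $(1+C/m)\E|\nabla f|^2\ge\mu_k(p)\E f^2$. So for large $m$ assumption (a) holds for every $\lambda\le1$. Applying \eqref{prod} to $F-\E F$ with $\lambda=\mu_1(p)$, we also get
\begin{equation}\label{gap}
\E|\nabla f|^2\ge c\Var f
\end{equation}
for all invariant $f$, with $c>0$ independent of $m$.

We turn to (b). On $\Om$,
\[
\frac{m-1}{r^2}=\frac{m-1}{m+1}\,e^{\frac2m(s-\log p-h)}\ge W:=\frac{m-1}{m+1}\Big(1+\frac2m\big(\min(s,\log m)-\log p-h\big)\Big).
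\]
As $\E\min(s,\log m)=1-\frac1m$ and $\E\log p=-h$, we have $\E W=1+O(m^{-2})$. Moreover $\beta:=\|W-\E W\|_\infty=O(m^{-1}\log m)$. If $\E f^2=1$, then
\[
\E(Wf^2)-\E W=\E\big[(W-\E W)(f^2-(\E f)^2)\big]\ge-2\beta\sqrt{\Var f}.
\]
Together with \eqref{gap}, this gives
\[
\E\Big(|\nabla f|^2+\frac{m-1}{r^2}f^2\Big)\ge\E W-\frac{\beta^2}c\ge1-C\,\frac{\log^2m}{m^2}.
\]
By Lemma \ref{split}, $\mu_k(\Om)\ge1-o(1/N)$. Therefore
\[
M_k^\circ(N)\ge\mu_k(\Om)^{N/2}|\Om|\ge(1-o(1))\,v_me^{h(p)}.
\]
With Lemma \ref{approx}(ii) and Step 1, this proves \eqref{asym}.

\smallskip
\noindent{\bf Step 3. Almost optimal densities.}
Apply Step 1 to $\rho=\rho_N$. By \eqref{asym}, $\log(M/v_m)\to H_k$. So \eqref{key} and Lemma \ref{approx}(i) force
\[
\int p^{1-\theta}\delta^2\to0\qquad\text{and}\qquad\int p^{1-\theta}\to1.
\]
Young's inequality gives $p^{1-\theta}\le p+2\theta\sqrt p$, so $\int(p^{1-\theta}-p)_+\to0$ by Lemma \ref{sqrt}. Hence $\int|p^{1-\theta}-p|\to0$, and then $\int p\,\delta^2\to0$. Finally,
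\[
\int\big|\rho-1_{\{|y|<R(x)\}}\big|=2M\int p\,\delta\le2M\Big(\int p\,\delta^2\Big)^{1/2}=o(M).\qedhere
\]
\end{proof}

\begin{remark}
The theorem of Bucur and Henrot and \eqref{asym} give $Z_2=2$, and disjoint balls give $Z_k\ge k$. The Gaussian density with covariance $2I$ on $\R^{k-1}$ has exactly $k$ eigenvalues below $1$, so $Z_k\ge2^{(k-1)/2}$. Consequently, for each $k\ge7$, a union of $k$ equal balls is not optimal in large dimension.
\end{remark}

\section{Growth with the index. Proof of Theorem \ref{th3}}\label{s4}

In this section all constants are absolute. The main point is that the Gaussian with covariance $2I$ has almost maximal entropy in $\mathcal P_k$.

\begin{proposition}\label{entropy}
For $k\ge2$, $\ H_k\le\frac{k-1}2\log(4\pi e)+Ck^{3/4}\log^2k$.
\end{proposition}

The eigenfunctions of this Gaussian at the level $1$ are quadratic polynomials, so we build test functions from quadratic forms. They have to satisfy $k$ unknown linear conditions. The next lemma shows that the remaining forms are rarely all small.

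We equip the symmetric $D\times D$ matrices with the Hilbert--Schmidt scalar product. Let $P$ be the orthogonal projection onto a subspace of codimension at most $k$, and set
\[
F(\xi)=|P(\xi\otimes\xi)|^2\in[0,1],\qquad F_*=F+k^{-8},\qquad\xi\in\mathbb S^{D-1}.
\]

\begin{lemma}\label{small}
Let $k$ be large and $k/4\le D\le k$. There is a subspace $E\subset\R^D$ with $\dim E\le k^{1/4}$ which has the following property. For $\zeta\in E$ with $|\zeta|<1$, let $J(\zeta)$ be the average of $F_*^{-D/2}$ over the sphere $\mathbb S^{D-1}\cap(\zeta+E^\perp)$. Then
\[
\log J(\zeta)\le C\big(k^{3/4}+k|\zeta|\big)\log k.
\]
\end{lemma}

\begin{proof}
Let $(A_j)$ be an orthonormal basis of $\ker P$. The matrix $\sum A_j^2$ is nonnegative and has trace at most $k$. Let $E$ be spanned by its eigenvectors with eigenvalue larger than $k^{3/4}$. Then $\dim E\le k^{1/4}$. Let $d=\dim E^\perp$, and put
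\[
\beta=\frac{d-1}2,\qquad\kappa=2\big(k^{3/4}+k|\zeta|\big).
\]
Write $\xi=s\om+\zeta$, where $s^2=1-|\zeta|^2$ and $\om$ lies in the unit sphere of $E^\perp$. Below, $\nabla$ and $\Delta$ are taken with respect to $\om$ on this sphere. By the choice of $E$,
\begin{equation}\label{R}
\sum_j|A_j\xi|^2\le k^{3/4}+k|\zeta|^2.
\end{equation}

\smallskip
\noindent{\bf Two differential inequalities.}
Let $\Xi=\xi\otimes\xi$ and $\Psi=P\Xi$, so that $F=|\Psi|^2=\langle\Psi,\Xi\rangle$. A unit tangent vector $v$ is orthogonal to $\xi$. Hence $\partial_v\Xi=s(v\otimes\xi+\xi\otimes v)$ is orthogonal to $\Xi$ and has squared norm $2s^2$. It follows that $\partial_vF=2\langle\Psi-F\Xi,\partial_v\Xi\rangle$. Since $|\Psi-F\Xi|^2=F(1-F)$,
\begin{equation}\label{grad}
|\nabla F|^2\le8F(1-F).
\end{equation}

Next, $\frac12\Delta F=|\nabla\Psi|^2+\langle\Psi,\Delta\Xi\rangle$. For the first term,
\[
|\nabla\Psi|^2=|\nabla\Xi|^2-\sum_j|\nabla(A_j\xi\cdot\xi)|^2\ge2(d-1)s^2-4\sum_j|A_j\xi|^2.
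\]
For the second, we use $\Delta\xi=-(d-1)(\xi-\zeta)$. If $\Pi$ is the projection onto the tangent space, then
\[
\Delta\Xi=-2(d-1)\Xi+(d-1)(\zeta\otimes\xi+\xi\otimes\zeta)+2s^2\Pi.
\]
As $|\Psi|\le1$ and $|\Pi|\le\sqrt k$, we get $\langle\Psi,\Delta\Xi\rangle\ge-2(d-1)F-2k|\zeta|-2\sqrt k$. Adding the two terms and using \eqref{R}, we find $\frac12\Delta F\ge2(d-1)(1-F)-8k|\zeta|-6k^{3/4}$. In particular,
\begin{equation}\label{lap}
\Delta F\ge8\beta(1-F)-8\kappa.
\end{equation}

\smallskip
\noindent{\bf Iteration.}
Integrals below are averages over $\om$. Let $I_\alpha=\int F_*^{-\alpha}$. For $\alpha\ge1$, integration by parts and \eqref{grad} give
\[
\int F_*^{-\alpha}\Delta F=\alpha\int F_*^{-\alpha-1}|\nabla F|^2\le8\alpha\int F_*^{-\alpha}(1-F).
\]
We combine this with \eqref{lap} and with $1-F\ge1-F_*$. For $1\le\alpha<\beta$ the result is
\[
(\beta-\alpha)(I_\alpha-I_{\alpha-1})\le\kappa I_\alpha.
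\]
If $\beta-\alpha\ge2\kappa$, this implies $I_\alpha\le I_{\alpha-1}\exp\frac{2\kappa}{\beta-\alpha}$. Let $a$ be the integer part of $(\beta-2\kappa)_+$. Starting from $I_0=1$, we obtain $\log I_a\le2\kappa(1+\log k)$. Finally $0\le\frac D2-a\le\frac12(\dim E+3)+2\kappa\le3\kappa$ and $F_*\ge k^{-8}$, so
\[
J(\zeta)=I_{D/2}\le k^{24\kappa}I_a.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Each $H_k$ is finite, so we may assume that $k$ is large. Let $X$ be a random vector in $\R^n$ with a regular density $p\in\mathcal P_k$. We write $h(X)$ for the entropy of its density. By Lemma \ref{approx}(ii) it suffices to bound $h(X)$. We use Gibbs' inequality: $h(X)\le-\E\log q(X)$ for every probability density $q$.

\smallskip
\noindent{\bf Step 1. Reduction to a support of polynomial size.}
Let $p_i$ be the density of the coordinate $X_i$. By contraction and Lemma \ref{sqrt}, $\int\sqrt{p_i}\le C\sqrt k$. Define
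\[
\Phi(x)=\big(\phi_i(x_i)\big)_{i\le n},\qquad\phi_i(t)=\int_0^t\min(1,k^3p_i).
\]
This map is $1$-Lipschitz, satisfies $|\Phi|\le k^4$, and is a $C^1$ diffeomorphism on the support of $p$. Since $\log_+s\le\sqrt s$,
\[
h(X)-h(\Phi(X))=\sum_i\int p_i\log_+\frac1{k^3p_i}\le k^{-3/2}\sum_i\int\sqrt{p_i}\le C.
\]
We replace $X$ by $\Phi(X)$. So we may assume that $X$ has a bounded density in $\mathcal P_k$ and that $|X|\le k^4$. We may also assume $h(X)\ge0$.

\smallskip
\noindent{\bf Step 2. Removal of dominant directions.}
For a subspace $V$ of dimension $D$, let $X_V$ be the orthogonal projection of $X$ onto $V$. Since $|X|\le k^4$, subadditivity of the entropy gives
\begin{equation}\label{sub}
h(X)\le h(X_V)+(n-D)\log(2k^4).
\end{equation}
Let $\ell(V)=\E\log|X_V|\le4\log k$. Gibbs' inequality, with $q$ proportional to $|x|^{1-D}$ on the ball of radius $k^4$, gives $h(X_V)\le(D-1)\ell(V)+C\log k$. With \eqref{sub} and $h(X)\ge0$, it follows that $\ell(V)\ge-C\log k$ whenever $D\ge n/2$.

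Start from $V=\R^n$ and put $\xi=X_V/|X_V|$. If some unit vector $e\in V$ satisfies $\E(\xi\cdot e)^2>k^{-3/4}$, replace $V$ by $V\cap e^\perp$. This lowers $\ell(V)$ by
\[
-\tfrac12\E\log\big(1-(\xi\cdot e)^2\big)\ge\tfrac12k^{-3/4}.
\]
For large $k$, the process therefore stops after at most $Ck^{3/4}\log k<n/2$ steps. We obtain a subspace $V$ such that
\begin{equation}\label{iso}
n-D\le Ck^{3/4}\log k,\qquad\E(\xi\cdot e)^2\le k^{-3/4}\ \text{ for all unit vectors }e\in V.
\end{equation}
We identify $V$ with $\R^D$ and write $Y=X_V$. By contraction, the density of $Y$ has $\mu_k\ge1$.

\smallskip
\noindent{\bf Step 3. The test functions.}
For a symmetric matrix $S$, the function $u_S(x)=(Sx\cdot x)/|x|$ is Lipschitz. By Lemma \ref{lin}, $\E u_S(Y)^2\le\E|\nabla u_S(Y)|^2$ for all $S$ in a subspace of codimension at most $k$. Let $P$ be the projection onto this subspace, and sum over an orthonormal basis of it. Since $\big|\nabla(x\otimes x/|x|)\big|^2=2D-1$, we get $\E\big(|Y|^2F(\xi)\big)\le2D-1$. As $|Y|\le k^4$,
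\begin{equation}\label{mom}
\E\big(|Y|^2F_*(\xi)\big)\le2D.
\end{equation}

Let $E$ and $J$ be given by Lemma \ref{small}, and let $\zeta$ denote the projection of $\xi$ onto $E$. By \eqref{iso}, $\E|\zeta|^2\le k^{-1/2}$. Hence
\[
\E\log J(\zeta)\le Ck^{3/4}\log k.
\]
Define $q$ in polar coordinates by
\[
q(t\xi)=(4\pi)^{-D/2}J(\zeta)^{-1}\exp\big(-t^2F_*(\xi)/4\big).
\]
Integrating first in $t$, we see that $\int q$ is the average of $F_*^{-D/2}/J(\zeta)$ over $\mathbb S^{D-1}$. This equals $1$ by the definition of $J$. Gibbs' inequality and \eqref{mom} now give
\[
h(Y)\le\frac D2\log(4\pi)+\frac D2+Ck^{3/4}\log k.
\]
The proposition follows from \eqref{sub} and \eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We write $a\asymp b$ if $a/b$ lies between two positive absolute constants. By Stirling's formula, $\om_mm^{m/2}\asymp m^{-1/2}(2\pi e)^{m/2}$ for $m\ge1$.

\smallskip
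\noindent{\bf The upper bound.}
Let $1\le k\le N$, and let $0\le\rho\le1$ have mass $M$ and $\mu_k(\rho)\ge1$. We use the coordinates and the functions $p$, $R$ of \eqref{marg}, and take expectations for $\rho/M$. Inequality \eqref{hardy} with $f=\min(|y|,T)$ gives $\E|y|^2\le m$ as $T\to\infty$. The variable $t=(|y|/R(x))^m=\om_m|y|^m/(Mp(x))$ has density at most $1$, so $\E\log t\ge\int_0^1\log t\,dt=-1$. By Jensen's inequality,
\[
-1\le\E\log t\le\log\om_m+\frac m2\log m-\log M+h(p).
\]
Therefore
\begin{equation}\label{unif}
M_k(N)\le e\,\om_mm^{m/2}e^{H_k}\le C\,Z_k\,m^{-1/2}(2\pi e)^{N/2}.
\end{equation}
In particular $M_1(N)$ is finite, and \eqref{asym} shows that
\begin{equation}\label{ball}
M_1^\circ(N)\asymp M_1(N)\asymp N^{-1/2}(2\pi e)^{N/2}\qquad\text{for all }N\ge1.
\end{equation}
Since $N\le km$, we deduce from \eqref{unif} and \eqref{ball} that $M_k(N)\le C\sqrt k\,Z_kM_1(N)$. The upper bound in \eqref{growth} follows from Proposition \ref{entropy}.

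\smallskip
\noindent{\bf The lower bound.}
The unit ball of $\R^n$ has at most $n+1=k$ Neumann eigenvalues below $2n$. This is clear for $n=1$. For $n\ge2$ we separate variables. Spherical harmonics of degree $l\ge2$ give eigenvalues at least $l(l+n-2)\ge2n$. In degree $0$ the second eigenvalue is $j_{n/2,1}^2$, the square of the first positive zero of the Bessel function of order $n/2$. It exceeds $2n+4$, by Rayleigh's identity $\sum_ij_{\nu,i}^{-2}=\frac1{4(\nu+1)}$. In degree $1$ the second eigenvalue of the radial equation is at least as large. Only the constant and the first $n$ eigenfunctions of degree $1$ remain.

Let $B'\subset\R^n$ be the ball of radius $\sqrt{2n}$, and let $B''\subset\R^m$ be the ball with $\mu_1(B'')=1$. By Weinberger's theorem, $|B''|=M_1^\circ(m)$. The eigenvalues of $B'\times B''$ are the sums of those of the factors, so $\mu_k(B'\times B'')\ge1$. By \eqref{ball},
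\[
M_k^\circ(N)\ge\om_n(2n)^{n/2}M_1^\circ(m)\ge c\,2^{n/2}(nm)^{-1/2}(2\pi e)^{N/2}\ge c'\,k^{-1/2}\,2^{k/2}M_1(N).
\]
This proves \eqref{growth}. The last assertion follows by raising \eqref{growth} and \eqref{ball} to the power $2/N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF12} P. R. S. Antunes, P. Freitas, \emph{Numerical optimization of low eigenvalues of the Dirichlet and Neumann Laplacians}, J. Optim. Theory Appl. 154 (2012), 235--257.

\bibitem{AO17} P. R. S. Antunes, \'E. Oudet, \emph{Numerical results for extremal problem for eigenvalues of the Laplacian}, in: Shape Optimization and Spectral Theory (A. Henrot, ed.), De Gruyter Open, 2017.

\bibitem{BBL81} R. Benguria, H. Brezis, E. H. Lieb, \emph{The Thomas--Fermi--von Weizs\"acker theory of atoms and molecules}, Comm. Math. Phys. 79 (1981), 167--180.

\bibitem{BH19} D. Bucur, A. Henrot, \emph{Maximization of the second non-trivial Neumann eigenvalue}, Acta Math. 222 (2019), 337--361.

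\bibitem{BMO} D. Bucur, E. Martinet, \'E. Oudet, \emph{Maximization of Neumann eigenvalues}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2204.11472.

\bibitem{CCFH} Y. H. Chan, S. Chen, F. Frick, J. T. Hull, \emph{Borsuk--Ulam theorems for products of spheres and Stiefel manifolds revisited}, arXiv:1902.00935.

\bibitem{dD24} J. de Dios Pont, \emph{Convex sets can have interior hot spots}, preprint, 2024.

\bibitem{FH88} E. Fadell, S. Husseini, \emph{An ideal-valued cohomological index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems}, Ergodic Theory Dynam. Systems 8$^*$ (1988), 73--85.

\bibitem{GNP09} A. Girouard, N. Nadirashvili, I. Polterovich, \emph{Maximization of the second positive Neumann eigenvalue for planar domains}, J. Differential Geom. 83 (2009), 637--662.

\bibitem{GNY04} A. Grigor'yan, Y. Netrusov, S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surv. Differ. Geom. IX (2004), 147--217.

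\bibitem{HLT26} Y. He, Y. Li, Q. Tang, \emph{A proof of the Ashbaugh--Benguria conjecture for reciprocal sums of Neumann eigenvalues}, arXiv:2606.08271.

\bibitem{Kr92} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\bibitem{Ma09} M. Mari\c{s}, \emph{On the symmetry of minimizers}, Arch. Ration. Mech. Anal. 192 (2009), 311--330.

\bibitem{Sz54} G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. 3 (1954), 343--356.

\bibitem{TW26} Q. Tang, Z. Wang, \emph{Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains}, arXiv:2612.14211.

\bibitem{We56} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956), 633--636.

\bibitem{ZV90} R. T. \v{Z}ivaljevi\'c, S. T. Vre\'cica, \emph{An extension of the ham sandwich theorem}, Bull. London Math. Soc. 22 (1990), 183--186.

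\end{thebibliography}

\end{document}
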